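\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bn}{\overline\nabla}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[CMC foliations of almost-Fuchsian manifolds]{Almost-Fuchsian manifolds with principal curvatures at most $4/5$ are foliated by constant mean curvature surfaces}
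\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to a conjecture of Thurston, a quasi-Fuchsian manifold containing a closed minimal surface with principal curvatures in $(-1,1)$ is foliated by closed surfaces of constant mean curvature (CMC). We prove this, in every genus, when the principal curvatures lie in $[-4/5,4/5]$. We also show that the constant $1$ in the conjecture cannot be increased, and that minimality cannot be dropped from its hypothesis. For every $\epsilon>0$ we construct a quasi-Fuchsian manifold with no CMC foliation which contains both a closed minimal surface with principal curvatures in $(-1-\epsilon,1+\epsilon)$ and a closed surface with principal curvatures in $(-1,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two, and let $M\cong\Sigma\times\R$ be a quasi-Fuchsian manifold. One calls $M$ \emph{nearly-Fuchsian} if it contains a closed surface homotopic to $\Sigma\times\{*\}$ with principal curvatures in $(-1,1)$, and \emph{almost-Fuchsian} if this surface can be chosen minimal. In the latter case the minimal surface is unique, by a theorem of Uhlenbeck \cite{Uhl}, and we write $\lambda_0(M)\in[0,1)$ for the maximum of its principal curvatures. This number vanishes exactly when $M$ is Fuchsian. We study how bounds on principal curvatures govern the existence of foliations by surfaces of \emph{constant mean curvature} (CMC), in the following sense.

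\begin{defi}
A \emph{CMC foliation} of $M$ is a diffeomorphism $\Sigma\times I\to M$, with $I$ an open interval, such that the image of each slice has constant mean curvature. It is \emph{monotone} if $I=(-1,1)$ and the image of $\Sigma\times\{H\}$ has mean curvature $H$ for every $H$.
\end{defi}

\subsection*{Historical perspective}
Mazzeo and Pacard \cite{MP} proved that the ends of a quasi-Fuchsian manifold are always foliated by CMC surfaces, and Quinn \cite{Qui} gave a second proof. The foliation need not extend to the whole manifold, as shown by examples of Wang and Huang--Wang \cite{Wan,HW13}. A conjecture attributed to Thurston predicts that every almost-Fuchsian manifold has a monotone CMC foliation. A proof was announced in the preprint \cite{Wan}, but the later literature \cite{CMS,HLZ} regards the conjecture as open.

Choudhury, Mazzoli and Seppi \cite{CMS} proved the conjecture in a neighbourhood of the Fuchsian locus. Their argument rests on the implicit function theorem and does not estimate the size of the neighbourhood. Huang, Lin and Zhang \cite{HLZ} then used a modified mean curvature flow to treat the manifolds whose minimal surface has second fundamental form of $C^1$ norm at most a certain constant $\epsilon\le 7\times10^{-6}$. This is the strongest previous result of which we are aware.

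The nearly-Fuchsian and almost-Fuchsian conditions were long expected to be equivalent, and in \cite[Definition 2.5]{KS07} it is the former that is called almost-Fuchsian. Nguyen, Schlenker and Seppi \cite{NSS} showed that the two classes differ. It is therefore natural to ask whether Thurston's conjecture could hold in the larger class.

\subsection*{Main results and outline of the strategy}
Our first result replaces the smallness assumptions of \cite{CMS,HLZ} by a bound of the same order as the conjectured one. It requires no hypothesis on the genus, on the injectivity radius, or on derivatives of the second fundamental form.

\begin{thmx}\label{thm:A}
Every almost-Fuchsian manifold $M$ with $\lambda_0(M)\le 4/5$ has a monotone CMC foliation. Its leaves are strictly stable normal graphs over the minimal surface, and they are the only closed embedded CMC surfaces in $M$ homotopic to $\Sigma\times\{*\}$.
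\end{thmx}

The second result limits how far a statement of this kind can go.

\begin{thmx}\label{thm:B}
For every $\epsilon>0$ there exist a closed surface $\Sigma$ and a quasi-Fuchsian manifold $M\cong\Sigma\times\R$ such that:
\begin{enumerate}
\item[$i)$] $M$ is nearly-Fuchsian;
\item[$ii)$] $M$ contains a closed embedded minimal surface, homotopic to $\Sigma\times\{*\}$, with principal curvatures in $(-1-\epsilon,1+\epsilon)$;
\item[$iii)$] $M$ has no CMC foliation, monotone or not.
\end{enumerate}
\end{thmx}

Thus the conjecture is false for nearly-Fuchsian manifolds. Moreover, let $\lambda_*$ be the largest number such that, in every genus, a minimal surface homotopic to $\Sigma\times\{*\}$ with principal curvatures in $(-\lambda_*,\lambda_*)$ forces the existence of a monotone CMC foliation. The two theorems give
$$4/5\le\lambda_*\le 1~.$$
Thurston's conjecture is the equality $\lambda_*=1$. We do not settle it: the range $4/5<\lambda_0(M)<1$ remains open.

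We prove Theorem \ref{thm:A} by a continuity method in $H$, starting from the minimal surface. As in \cite{HLZ}, we work with graphs over the minimal surface and study their height and their angle function. A CMC graph lies in a slab of width $0.76$ between two equidistant surfaces. We bound its angle function from below by a barrier that depends on the position in the slab (Proposition \ref{prop:angle}). The derivatives of the second fundamental form that arise here are controlled by a Bernstein-type inequality (Lemma \ref{lem:bernstein}). We then show that the height and angle bounds alone imply strict stability (Proposition \ref{prop:stable}). In particular, unlike in \cite{CMS}, we never need the leaves to have principal curvatures in $(-1,1)$.

For Theorem \ref{thm:B} we use catenoids as barriers, an idea of Thurston developed in \cite{Wan,HW13,HW15}. Those works use minimal catenoids. We use CMC catenoids with mean curvature close to a critical value $H_*\in(0,1)$, near which the two boundary circles of a very thin catenoid can coincide. They obstruct CMC foliations whenever one component of the domain of discontinuity contains a suitable dumbbell, which may be arbitrarily slender (Proposition \ref{prop:obstruction}). We realize such dumbbells in nearly-Fuchsian manifolds by means of Epstein surfaces and Poincar\'e series, and we estimate the minimal surface by a blow-up argument. The construction gives no control on the genus.

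\section{Preliminaries}

\subsection{Conventions}
The shape operator of a surface with unit normal $N$ is $B=\bn N$, where $\bn$ is the ambient connection, and its mean curvature is $\frac12\operatorname{tr}B$. We identify self-adjoint endomorphisms with bilinear forms. Under a variation with normal speed $f$, the derivative of $\operatorname{tr}B$ on a CMC surface is
$$Lf=-\Delta f+(2-|B|^2)f~.$$
A closed CMC surface is \emph{strictly stable} if $L$ is positive definite.

We shall often use the \emph{comparison principle}: if two smooth domains $U\subset U'$ share a boundary point, then at that point the mean curvature of $\partial U$ is at least that of $\partial U'$, both being computed with the outward normal.

For a quasi-Fuchsian manifold, $\Omega^+$ and $\Omega^-$ denote the two components of the complement of the limit set. The convex hull in $\Hyp^3$ of a closed set $\Lambda\subset\CP^1$ is denoted by $\Hull(\Lambda)$.

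\subsection{Small principal curvatures and Epstein surfaces}\label{sec:epstein}
The following facts are due to Epstein \cite{Eps84,Eps86}; see also \cite[Section 4]{ES}.

\begin{prop}\label{prop:small}
A complete connected immersed surface in $\Hyp^3$ with principal curvatures in $[-\kappa_0,\kappa_0]$, where $\kappa_0<1$, is a properly embedded disc. It is quasi-isometrically embedded, with constants depending only on $\kappa_0$. Its ideal boundary is a quasicircle, and its two hyperbolic Gauss maps are diffeomorphisms onto the two complementary components. If the immersion is defined on $\widetilde\Sigma$ and is equivariant under a representation of $\pi_1(\Sigma)$, then the representation is quasi-Fuchsian.
\end{prop}

Let $g$ be the metric of $\Hyp^2$, let $f:\Hyp^2\to\CP^1$ be a locally injective holomorphic map with Schwarzian derivative $\phi$, and let $v$ be a smooth function on $\Hyp^2$. Epstein's envelope of horospheres associates to $(f,e^{2v}g)$ a map $\Hyp^2\to\Hyp^3$. It is natural under M\"obius transformations and depends continuously on the data in $C^\infty_{\rm loc}$. Define an endomorphism $B^*$ by
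\begin{equation}\label{eq:Bstar}
e^{2v}g(B^*\cdot,\cdot)=g+2\nabla^2v-2\,\dd v^2+|\dd v|^2g-2\re\phi~.
\end{equation}
If $B^*$ is positive definite, the Epstein map is an immersion having $f$ as one of its Gauss maps. Its first fundamental form and shape operator are
\begin{equation}\label{eq:epstein}
\tfrac14e^{2v}g\big((\Id+B^*)\cdot,(\Id+B^*)\cdot\big)\qquad\text{and}\qquad\pm(\Id+B^*)^{-1}(\Id-B^*)~,
\end{equation}
so its principal curvatures lie in $(-1,1)$. When $e^{2v}g=f^*(|\dd z|^2/\rho^2)$, the expression of $B^*$ in the coordinate $z$ of the target is
\begin{equation}\label{eq:Bstarflat}
B^*=|\nabla\rho|^2\,\Id-2\rho\,\nabla^2\rho~,
\end{equation}
with Euclidean derivatives. See \cite{Eps84,Eps86,KS08} and \cite[Section 3]{Dum}.

\subsection{The equidistant foliation}
Let $M$ be almost-Fuchsian. We identify $\Sigma$ with its minimal surface, with metric $g_0$, shape operator $A$ and principal curvatures $\pm\lambda$, where $\lambda\geq0$. By \cite{Uhl}, the normal exponential map identifies $M$ with
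$$\big(\Sigma\times\R,\ \dd r^2+g_0(D\cdot,D\cdot)\big)~,\qquad D=\cosh r\,\Id+\sinh r\,A~.$$
Put $W=\bn\partial_r$. It vanishes on $\partial_r$. On horizontal vectors it is the shape operator of the level sets of $r$, with eigenvalues $k_\pm=\tanh(r\pm\artanh\lambda)$. Setting $n=(1+\lambda^2)/(1-\lambda^2)$, we have
\begin{equation}\label{eq:h}
h:=k_++k_-=\frac{2\sinh 2r}{\cosh 2r+n}~,\qquad 1+k_+k_-=\frac{2\cosh 2r}{\cosh 2r+n}~.
\end{equation}

Identify horizontal vectors with vectors tangent to $\Sigma$ by parallel transport along the $r$-lines. For horizontal $X,Y,Z$,
\begin{equation}\label{eq:nablaW}
\begin{aligned}
(\bn_XW)(Y,\partial_r)&=-\langle WX,WY\rangle~,\\
(\bn_{\partial_r}W)(X,Y)&=\langle X,Y\rangle-\langle WX,WY\rangle~,\\
(\bn_XW)(Y,Z)&=\nabla A(D^{-1}X,D^{-1}Y,D^{-1}Z)~,
\end{aligned}
\end{equation}
and the components in which $\partial_r$ occurs at least twice vanish. The first identity follows from $W\partial_r=0$, and the second is the Riccati equation. For the third, the Codazzi equation shows that covariant differentiation along $X$ in a level set corresponds to $\nabla_{D^{-1}X}$, and one applies this to $W=\coth r\,\Id-D^{-1}/\sinh r$.

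\subsection{A Bernstein-type inequality}
The tensor $\nabla A$ is symmetric and trace-free. After identifying a tangent plane isometrically with $\C$, it therefore has the form
$$\nabla A(X,Y,Z)=\re(\omega XYZ)~,\qquad\omega\in\C~.$$
We write $\xi=|\omega|$.

\begin{lemma}\label{lem:bernstein}
If $\lambda\le4/5$ on $\Sigma$, then $\xi^2\le 6.02\,(1-\lambda^2)^3$.
\end{lemma}

\begin{proof}
Write locally $g_0=e^{2\varphi}|\dd z|^2$ and $A=\re(Q\,\dd z^2)$ with $Q$ holomorphic. Put $Q_1=Q_z-4\varphi_zQ$ and $Q_2=(Q_1)_z-6\varphi_zQ_1$. Then $s:=\lambda^2=e^{-4\varphi}|Q|^2$ and $\xi^2=e^{-6\varphi}|Q_1|^2$. With $\kappa=1+s$, the Gauss equation reads $4\varphi_{z\bar z}=\kappa e^{2\varphi}$, and it gives
$$(Q_1)_{\bar z}=-\kappa e^{2\varphi}Q~,\qquad (Q_2)_{\bar z}=-\left(\tfrac52\kappa+s\right)e^{2\varphi}Q_1~.$$
At a point where we have normalized $\varphi=0$, it follows that
\begin{align*}
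s_z&=Q_1\overline Q~,&\tfrac14\Delta s&=\xi^2-\kappa s~,\\
(\xi^2)_z&=Q_2\overline{Q_1}-\kappa Q_1\overline Q~,&\tfrac14\Delta\xi^2&=|Q_2|^2+\kappa^2s-\left(\tfrac72+\tfrac{11}2s\right)\xi^2~.
\end{align*}
For $\epsilon>0$ let $G(s)=(\frac72+\epsilon)s+\frac{11}8s^2$, and consider a maximum point of $\xi^2+G(s)$. Suppose that $\xi\ne0$ there. The vanishing of the gradient gives $|Q_2|^2=(G'-\kappa)^2s$. Since $G'>2\kappa$, we obtain
$$\tfrac14\Delta\big(\xi^2+G(s)\big)=(G'-\kappa)(G'-2\kappa)s+\epsilon\xi^2>0~,$$
which is impossible. Hence $\xi=0$ at the maximum, and $\xi^2+G(s)\le G(0.64)$ everywhere. Using the convexity of $G$ and letting $\epsilon\to0$, we get $\xi^2\le5.26\,(0.64-s)$. Finally, $(0.64-s)/(1-s)^3$ is largest at $s=0.46$, where it is less than $1.144$.
\end{proof}

\section{Estimates for CMC graphs}\label{sec:estimates}

In this section and the next, $M$ is almost-Fuchsian with $\lambda_0(M)\le4/5$. Thus $\artanh\lambda\le\log3$ and $1\le n\le41/9$. We consider the graph $S$ of a smooth function $u:\Sigma\to\R$, and we assume that $S$ has constant mean curvature
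$$H=\tanh t\in[0,1)$$
with respect to its upward normal $N$. We set
$$\ell=0.38~,\qquad x=r-t-\ell~.$$
Since $e^{4\ell}>4.57>41/9$, we have
\begin{equation}\label{eq:n}
\sinh t\le n\sinh t\le\tfrac{41}9\sinh t\le\sinh(t+4\ell)~.
\end{equation}

\subsection{The height}

\begin{lemma}\label{lem:height}
At every point of $S$:
\begin{enumerate}
\item[$i)$] $|x|\le\ell$;
\item[$ii)$] $-2(\ell-x)\le h-2H\le2(\ell+x)$;
\item[$iii)$] $H-1\le k_-\le k_+\le H+4/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function
$$m(r)=\frac{\sinh2r}{\cosh2r+41/9}=\frac{\tanh(r+\log3)+\tanh(r-\log3)}2$$
has derivative in $(0,1)$, and $m(r)\le h/2\le\tanh r$ for $r\ge0$. By the comparison principle, $H\le h/2$ at the minimum of $r$ on $S$, which forces $r\ge0$ there. Likewise $H\ge h/2$ at the maximum. Therefore
$$m(r)\le H\le\tanh r\qquad\text{on }S~.$$
The last inequality in \eqref{eq:n} is equivalent to $m(t+2\ell)\ge H$, so $i)$ follows. Item $ii)$ follows from
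$$m(r)-m(t+2\ell)\le h/2-H\le\tanh r-\tanh t~.$$
For $iii)$, we have $H-k_-\le\tanh r-\tanh(r-\log3)\le2\tanh(\frac12\log3)=1$, and
$$k_+-H\le\tanh(r+\log3)-m(r)=\frac{\tanh(r+\log3)-\tanh(r-\log3)}2\le\frac45~.\qedhere$$
\end{proof}

\subsection{The angle function}
Let $c=\langle N,\partial_r\rangle\in(0,1]$ be the angle function of $S$, and let $\sigma=\sqrt{1-c^2}$. At a point of $S$, choose a horizontal orthonormal pair $e,e_2$ such that $N=c\,\partial_r-\sigma e$, and put $e_1=c\,e+\sigma\partial_r$. Then $e_1,e_2$ is an orthonormal basis of $TS$. We write
$$a=W(e,e)~,\qquad b=W(e,e_2)~,\qquad d=W(e_2,e_2)~,$$
so that $h=a+d$. The gradient and the Laplacian of $r$ on $S$ are $\nabla r=\sigma e_1$ and
\begin{equation}\label{eq:E}
E:=\Delta r=c^2a+d-2Hc=(h-2H)+\sigma^2(H-a)+(1-c)^2H~.
\end{equation}
The derivatives of $A$ will enter only through the quantity
$$C=c^2(\bn_eW)(e,e)+(\bn_{e_2}W)(e_2,e)~.$$

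\begin{lemma}\label{lem:C}
At a point of $S$ where $c\ge0.7$, we have $\sigma|C|\le0.97\,(1-k_-^2)$.
\end{lemma}

\begin{proof}
Let $p\ge q$ be the eigenvalues of $D^{-1}$. Then $p=(\cosh r-\lambda\sinh r)^{-1}$, so $(1-\lambda^2)p^2=1-k_-^2$. By Lemma \ref{lem:bernstein},
$$\xi^2p^6\le6.02\,(1-k_-^2)^3~.$$
Regard $X=D^{-1}e$ and $Y=D^{-1}e_2$ as complex numbers. By \eqref{eq:nablaW} we have $|C|\le\xi\,|X|\,|c^2X^2+Y^2|$. Moreover $|X|^2+|Y|^2=p^2+q^2$ and $|\im(X\overline Y)|=pq$. Write $|X|^2=p^2\alpha$ and $q^2=p^2\beta$, so that $0\le\beta\le\alpha\le1$. Then
$$C^2\le\xi^2p^6\,\alpha\left[(1+\beta-\sigma^2\alpha)^2-4c^2\beta\right]~.$$
The bracket is convex in $\beta$. It equals $(1-\sigma^2\alpha)^2$ at $\beta=0$ and $(1-c^2\alpha)^2$ at $\beta=\alpha$. Since $y(1-y)^2\le4/27$ on $[0,1]$, we conclude that
$$\sigma^2C^2\le\frac4{27}\max\left\{1,\frac{\sigma^2}{c^2}\right\}\xi^2p^6\le\frac4{27}\cdot\frac{51}{49}\cdot6.02\,(1-k_-^2)^3\le0.93\,(1-k_-^2)^2~.\qedhere$$
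\end{proof}

Our barrier for the angle function is
$$\psi=0.7+2x^2~.$$
By Lemma \ref{lem:height}, $0.7\le\psi\le0.9888<1$ on $S$. Primes will denote derivatives with respect to $r$.

\begin{prop}\label{prop:angle}
If $c\ge\psi$ on $S$, then $c>\psi$ on $S$.
\end{prop}

\begin{proof}
Suppose that $c=\psi$ at some point. We compute $\Delta(\psi-c)$ there and show that it is positive, which is absurd.

\emph{Step 1: the Laplacian at the contact point.} We have $\dd c(X)=B(X,\nabla r)+W(X,N)$. Since $H$ is constant, the Codazzi equation gives
$$\Delta c=-c|B|^2+2\sum_{i,j}B_{ij}W(e_i,e_j)-2H\,W(N,N)+\sum_i(\bn_{e_i}W)(e_i,N)~.$$
The first sum equals $c^2aB_{11}+2cbB_{12}+dB_{22}$, and $W(N,N)=\sigma^2a$. By \eqref{eq:nablaW},
$$\sum_i(\bn_{e_i}W)(e_i,N)=-c(1-3\sigma^2)(a^2+b^2)-c\sigma^2-c(b^2+d^2)-\sigma C~.$$
At the contact point we have $\sigma>0$ and $\nabla c=\psi'\sigma e_1$. Hence
$$B_{11}=ca+\psi'~,\qquad B_{12}=b~,\qquad cB_{22}=c(2H-B_{11})=d-E-c\psi'~.$$
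We substitute these values and use $\Delta\psi=4\sigma^2+\psi'E$. The result is
\begin{equation}\label{eq:contact}
\Delta(\psi-c)=4\sigma^2+\Pi-\sigma^2R+\sigma C~,
\end{equation}
where
$$\Pi=\frac1c(E+c\psi')^2+\psi'(E+c\psi')~,\qquad R=2ca^2+3cb^2+\frac{d^2}c-c-2Ha~.$$

\emph{Step 2: the terms $R$ and $C$.} Since $c\le1$,
$$R\le2c|We|^2+\frac1c|We_2|^2-c-2H\,W(e,e)~.$$
The right-hand side is a convex combination of its values when $e$ is one of the two eigenvectors of $W$. These values are
\begin{align*}
R_1&=2ck_-^2+\frac{k_+^2}c-c-2Hk_-\le2ck_-^2+\frac{\sigma^2}c+\frac12~,\\
R_2&=2ck_+^2+\frac{k_-^2}c-c-2Hk_+\le\frac{k_-^2}c+2ck_+(k_+-H)-c\le\frac{k_-^2}c+0.6~.
\end{align*}
Here we used $0\le k_+<1$ and item $iii)$ of Lemma \ref{lem:height}, which gives in particular $-2Hk_-\le2H(1-H)\le1/2$. For $c\ge0.7$, both $2c\sigma^2$ and $\sigma^2/c$ are less than $0.97$. Thus
$$\sigma^2R\le0.97\,k_-^2+\sigma^4/c+0.6\,\sigma^2~.$$
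Together with Lemma \ref{lem:C} and \eqref{eq:contact}, this yields
$$\Delta(\psi-c)\ge F(c)+\Pi-0.97~,\qquad F(c)=3.4\,(1-c^2)-\frac{(1-c^2)^2}c~.$$

\emph{Step 3: conclusion.} Put $y=|x|\le\ell$, so that $c=0.7+2y^2$ and $|\psi'|=4y$. On $[0.7,1]$, the derivative $\dd F/\dd c=-6.8c+4\sigma^2+\sigma^4/c^2$ lies in $[-6.8c,0)$. Also $F(0.78)>1.134$.

If $y\le0.2$, then $c\le0.78$ and $\Pi\ge-c\psi'^2/4\ge-0.125$. So $F(c)+\Pi>1$.

Now let $y\ge0.2$. By \eqref{eq:E} and Lemma \ref{lem:height},
$$|E-(h-2H)|\le\sigma^2+(1-c)^2=2(1-c)~,\qquad\psi'(h-2H)\ge-8y(\ell-y)~.$$
Therefore
$$\Pi\ge\psi'(E+c\psi')\ge4y\big(4cy-2(\ell-y)-2(1-c)\big)=32y^4+16y^3+19.2y^2-5.44y~.$$
Call the last polynomial $\Pi_0(y)$. We have $\Pi_0(0.2)=-0.1408$, and for $y\ge0.2$
$$\frac{\dd}{\dd y}\big(F(0.7+2y^2)+\Pi_0(y)\big)\ge73.6y^3+48y^2+19.36y-5.44>0~.$$
Hence $F(c)+\Pi>0.99$. In both cases $\Delta(\psi-c)>0$.
\end{proof}

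\section{Foliations of almost-Fuchsian manifolds}

\subsection{Stability}
We keep the assumptions and notation of Section \ref{sec:estimates}. When the second variation is written in graph coordinates, it involves neither the second fundamental form of $S$ nor the derivatives of $A$. This is what allows us to deduce stability from a first order bound.

\begin{prop}\label{prop:stable}
If $c\ge0.7$ on $S$, then $S$ is strictly stable.
\end{prop}

\begin{proof}
\emph{Step 1: the second variation.} Let $J=\det D$, and let $|\cdot|_r$ be the norm defined by $g_0(D\cdot,D\cdot)$. The function $u$ is a critical point of
$$u\longmapsto\int_\Sigma\left(J\sqrt{1+|\dd u|_r^2}\,\Big|_{r=u}-2H\int_0^uJ\,\dd r\right)\dd a_{g_0}~.$$
The variation $u+\epsilon f$ has normal speed $cf$, so the second derivative of this functional in the direction $f$ is $\int_Scf\,L(cf)$. We can also compute it directly. Along $S$ we have
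\begin{gather*}
J'=hJ~,\qquad J''=2(1+k_+k_-)J~,\qquad|\dd u|_r^2=\sigma^2/c^2~,\\
(|\dd u|_r^2)'=-2a\,\sigma^2/c^2~,\qquad(|\dd u|_r^2)''=(6a^2+6b^2-2)\,\sigma^2/c^2~,
\end{gather*}
and the area form of $S$ is $c^{-1}J\,\dd a_{g_0}$. Writing $f_i=\dd f(e_i)$, we find
\begin{equation}\label{eq:second}
\int_Scf\,L(cf)=\int_Sc^2(f_1^2+f_2^2)+2\sigma f\big((d-c^2a)f_1-2cbf_2\big)+Vf^2~,
\end{equation}
where
$$V=2+2k_+k_--2Hhc+\sigma^2(3a^2+3b^2-1-2ha-\sigma^2a^2)~.$$
For any $C^1$ function $\gamma$ of $r$, the divergence theorem applied to $\gamma f^2\nabla r$ gives
$$0=\int_S2\sigma\gamma ff_1+(\gamma E+\gamma'\sigma^2)f^2~.$$
We add this to \eqref{eq:second} and complete the squares in $f_1$ and $f_2$. The remaining coefficient of $f^2$ is $V+\gamma E+\gamma'\sigma^2-\sigma^2c^{-2}(d+\gamma-c^2a)^2-4\sigma^2b^2$. Expanding it, we obtain
\begin{equation}\label{eq:lower}
\int_Scf\,L(cf)\ge\int_S\big(V_0+\sigma^2(\gamma'-\Phi)\big)f^2~,
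\end{equation}
with
$$V_0=2+2k_+k_--2Hh+\gamma(h-2H)~,\qquad\Phi=1-a\gamma-\frac{2H(h+\gamma)}{1+c}+b^2+\frac{(d+\gamma)^2}{c^2}~.$$

\emph{Step 2: the choice of $\gamma$.} Put $w=1+|\gamma|$. We claim that
\begin{equation}\label{eq:Phi}
\Phi\le w+w^2/c^2~.
\end{equation}
Indeed, $1-a\gamma\le w$, $h\ge0$, and $b^2+(d+\gamma)^2=|We_2+\gamma e_2|^2\le\max_\pm(k_\pm+\gamma)^2$. This proves \eqref{eq:Phi} when $\gamma\ge0$. When $\gamma<0$, the bound $k_\pm\ge H-1$ gives $(k_\pm+\gamma)^2\le w^2-2H|\gamma|$. The resulting gain of $2H|\gamma|/c^2$ absorbs the term $2H|\gamma|/(1+c)$, and the claim follows.

Since $\log1.49>0.39>\ell$, we may define on $|x|\le\ell$
$$\gamma=\operatorname{sgn}(x)\left(\frac{0.49}{e^s-1}-1\right)~,\qquad s=\log1.49-|x|>\ell-|x|~.$$
This function vanishes at $x=0$, is of class $C^1$, and solves $\gamma'=w+w^2/0.49$. By \eqref{eq:Phi}, $\gamma'\ge\Phi$. Moreover $\gamma$ has the sign of $x$, and
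\begin{equation}\label{eq:gamma}
|\gamma|\le\frac1s-1<\coth s-1=\frac2{e^{2s}-1}~.
\end{equation}

\emph{Step 3: positivity of $V_0$.} Let $\theta=2r-t=t+2\ell+2x$. By \eqref{eq:h},
$$V_0=\frac{2\big[2\cosh\theta-\gamma\,(n\sinh t-\sinh\theta)\big]}{\cosh t\,(\cosh2r+n)}~.$$
If $x\ge0$, then $n\sinh t\le\sinh(t+4\ell)\le\sinh(\theta+2s)$ by \eqref{eq:n}. If $x\le0$, then $n\sinh t\ge\sinh t\ge\sinh(\theta-2s)$. The addition formula gives $|\sinh(\theta\pm2s)-\sinh\theta|\le(e^{2s}-1)\cosh\theta$. In both cases, \eqref{eq:gamma} therefore implies
$$\gamma\,(n\sinh t-\sinh\theta)\le|\gamma|\,(e^{2s}-1)\cosh\theta<2\cosh\theta~.$$
So $V_0>0$, and \eqref{eq:lower} shows that $L$ is positive definite.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The minimal surface is the graph of $u_0=0$. It satisfies $c=1>\psi$ and is strictly stable. By the implicit function theorem, it belongs to a smooth family of graphs $u_H$ of mean curvature $H$, for $H$ near $0$. Let $[0,H_0)$, with $H_0\le1$, be the largest interval to which this family extends smoothly with $c>\psi$. Recall that $\psi$ depends continuously on $H$.

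By Proposition \ref{prop:stable}, all these graphs are strictly stable. The normal speed $f=c\,\partial_Hu_H$ solves $Lf=2$. Testing this equation against the negative part of $f$ shows that $f\ge0$. A zero of $f$ would be a minimum at which $\Delta f=-2$. Hence $\partial_Hu_H>0$.

Suppose that $H_0<1$. Lemma \ref{lem:height} and the inequality $c\ge0.7$ bound the functions $u_H$ in $C^1$. The H\"older gradient estimate for quasilinear equations and the Schauder estimates \cite[Chapters 6 and 13]{GT} then bound them in every $C^k$. Being monotone in $H$, they converge smoothly as $H\to H_0$ to a graph of mean curvature $H_0$ on which $c\ge\psi$. By Propositions \ref{prop:angle} and \ref{prop:stable}, this graph satisfies $c>\psi$ and is strictly stable. The implicit function theorem extends the family beyond $H_0$, a contradiction. Thus $H_0=1$.

Replacing $r$ by $-r$, we extend the family to $H\in(-1,0]$ in the same way. We now have $\partial_Hu_H>0$ on $\Sigma\times(-1,1)$, and $u_H\to\pm\infty$ as $H\to\pm1$ by Lemma \ref{lem:height}. Therefore $(p,H)\mapsto(p,u_H(p))$ is a monotone CMC foliation.

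Finally, let $S'$ be a closed embedded surface homotopic to $\Sigma\times\{*\}$, with constant mean curvature $H'$. It separates the two ends of $M$. Let $H_{\min}$ and $H_{\max}$ be the extreme parameters of the leaves that it meets. The comparison principle gives $H_{\max}\le H'\le H_{\min}$, so $S'$ is a leaf.
\end{proof}

\section{Nearly-Fuchsian manifolds without CMC foliations}

This section is independent of the previous two. We use the upper half-space model, with coordinates $(x_1,x_2,x_3)$, and we write $z=x_1+ix_2$ on its boundary. The \emph{distance} between two disjoint closed round discs of $\CP^1$ is the distance between the planes spanned by their boundary circles. It determines the pair of discs up to a M\"obius transformation.

\subsection{Thin CMC catenoids}
Rotational CMC surfaces in $\Hyp^3$ are classical, see \cite{Gom,CMT}. We derive the two properties that we need. In the coordinates $(z,x_3)=e^\zeta(e^{i\vartheta}\cos\alpha,\sin\alpha)$, the metric is $(\dd\alpha^2+\dd\zeta^2+\cos^2\alpha\,\dd\vartheta^2)/\sin^2\alpha$. The boundary of a region $|\zeta|\le Z(\alpha)$ has mean curvature $H$ with respect to the outward normal precisely when $P=-Z'/\sqrt{1+Z'^2}$ satisfies
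$$\left(\frac{\cos\alpha}{\sin^2\alpha}\,P\right)'=2H\,\frac{\cos\alpha}{\sin^3\alpha}~.$$
For $H\in[0,1)$ and $\mu>0$, take the solution
$$P(\alpha)=\mu\,\frac{\sin^2\alpha}{\cos\alpha}-H\cos\alpha~.$$
It increases from $-H$ to $1$ on an interval $[0,\alpha_0]$ with $\alpha_0<\pi/2$. Set
$$Z(\alpha)=\int_\alpha^{\alpha_0}\frac P{\sqrt{1-P^2}}~,\qquad\omega(H,\mu)=Z(0)~.$$
The function $\omega$ is continuous.

Suppose that $\omega=\omega(H,\mu)\ge0$. As $Z$ is strictly concave, it is positive on $(0,\alpha_0)$. The region
$$T(H,\mu)=\{0<\alpha\le\alpha_0,\ |\zeta|\le Z(\alpha)\}$$
is then bounded by a smooth embedded annulus of mean curvature $H$. It misses the vertical axis, and it contains the plane $\{\zeta=0\}$ outside a compact set. Its ideal boundary is $\{e^{-\omega}\le|z|\le e^\omega\}$.

\begin{lemma}\label{lem:catenoid}
There exists $H_*\in(0,1)$ with the following properties.
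\begin{enumerate}
\item[$i)$] For every large $\mu$ there is $H_1(\mu)\in(0,H_*)$ with $\omega(H_1(\mu),\mu)=0$. As $\mu\to\infty$, the regions $T(H_1(\mu),\mu)$ shrink to the unit circle in the Euclidean metric.
\item[$ii)$] For every $H_2\in[0,H_*)$, the function $\omega(H_2,\cdot)$ takes all sufficiently small positive values.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P+H=\mu\,j(\alpha)^2$, where
$$j(\alpha)^2=\frac{\sin^2\alpha}{\cos\alpha}+\frac H\mu(1-\cos\alpha)~.$$
Near the origin, $j$ is an analytic function of $(\alpha,H/\mu)$ which is odd in $\alpha$. For $H/\mu=0$ it equals $\alpha+\alpha^3/12+O(\alpha^5)$. Also $\alpha_0=O(\mu^{-1/2})$. Hence, as $\mu\to\infty$ and uniformly in $H$, the derivative $j'$ is strictly increasing on $[0,\alpha_0]$ and tends uniformly to $1$. Taking $P$ as the variable of integration, we get
\begin{equation}\label{eq:omega}
2\sqrt\mu\;\omega(H,\mu)=\int_{-H}^1\frac P{\sqrt{(1-P^2)(P+H)}}\,\frac{\dd P}{j'}~.
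\end{equation}
The same substitution on $\{P\ge0\}$ shows that $\max Z=O(\mu^{-1/2})$.

Let $I(H)$ be the integral in \eqref{eq:omega} with $j'$ replaced by $1$. It is continuous in $H$, positive at $H=0$, and tends to $-\infty$ as $H\to1$. Let $H_*$ be its first zero. Since $2\sqrt\mu\,\omega(H,\mu)\to I(H)$, item $ii)$ follows.

For $H=H_*$ and $\mu$ large, let $j_0'$ be the value of $j'$ at $P=0$. As $I(H_*)=0$, we may replace $1/j'$ by $1/j'-1/j'_0$ in \eqref{eq:omega}. This makes the integrand negative for $P\neq0$. So $\omega(H_*,\mu)<0<\omega(0,\mu)$, and $i)$ follows by continuity.
\end{proof}

\subsection{An obstruction to CMC foliations}
We write $\overline D(z,R)$ for the closed Euclidean disc with centre $z$ and radius $R$.

\begin{prop}\label{prop:obstruction}
For every $\eta\in(0,1/10)$ there exists $\delta\in(0,\eta)$ such that a quasi-Fuchsian manifold has no CMC foliation if it satisfies the following three conditions:
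\begin{enumerate}
\item[$(a)$] $\Omega^-$ contains the segment $[1,5]$ and the discs $\overline D(1,\eta)$ and $\overline D(5,\eta)$;
\item[$(b)$] $\Omega^+$ contains the two discs $\overline D(3\pm i(1+\delta),1)$;
\item[$(c)$] there are closed round discs $D^\pm\subset\Omega^\pm$ at distance less than $\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: two barriers.} Fix an isometry sending the unit circle to $\R\cup\{\infty\}$. Let $T_1$ be the image of $T(H_1,\mu)$, where $H_1=H_1(\mu)$, and let $\mathcal B=[1,5]\times[-1,1]\times(0,1]$. By Lemma \ref{lem:catenoid} we can fix $\mu$ so large that $T_1\cap\mathcal B$ lies within Euclidean distance $\eta/2$ of $[1,5]$. Consider the half-balls over $\overline D(1,\eta)$ and $\overline D(5,\eta)$. Their closed hyperbolic neighbourhoods of radius $\artanh H_1$ have boundaries of mean curvature $H_1$, and their interiors cover $T_1\cap\partial\mathcal B$.

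Let $U^-$ be the union of these two neighbourhoods with $T_1\cap\mathcal B$. Its ideal boundary is the compact set in $(a)$. Near each of its boundary points, $U^-$ contains a smooth domain whose boundary passes through that point and has mean curvature $H_1$.

Fix $H_2\in(H_1,H_*)$. The distance between the discs in $(b)$ tends to $0$ with $\delta$. For small $\delta$, Lemma \ref{lem:catenoid} thus provides an isometric copy $T_2$ of some $T(H_2,\mu')$ such that the ideal boundary of $U^+=\Hyp^3\setminus\operatorname{int}T_2$ consists of these two discs. The set $U^+$ contains the axis of $T_2$, which passes through $(3,0,\sqrt{2\delta+\delta^2})$. Since $T_1$ contains the plane $\{x_2=0\}$ outside a compact set, this point also lies in $U^-$ for small $\delta$. We fix $\delta\in(0,\eta)$ so that
$$U^-\cap U^+\ne\emptyset\qquad\text{and}\qquad\delta<\artanh H_2-\artanh H_1~.$$

\emph{Step 2: comparison with the leaves.} Suppose that a manifold satisfying $(a)$--$(c)$ has a CMC foliation. Parameterize the leaves by $\R$ and lift the parameter to a submersion $\tau:\Hyp^3\to\R$. We choose its sign so that $\tau\to\pm\infty$ at the points of $\Omega^\pm$. Let $H(\tau)$ be the mean curvature of a leaf with respect to the direction of increasing $\tau$.

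By $(a)$, $\tau$ attains a maximum $\tau_-$ on $U^-$. By $(b)$, it attains a minimum $\tau_+$ on $U^+$. Both are attained at boundary points. The comparison principle and $U^-\cap U^+\ne\emptyset$ give
\begin{equation}\label{eq:order}
H(\tau_-)\le H_1<H_2\le H(\tau_+)~,\qquad\tau_+\le\tau_-~.
\end{equation}
This already excludes monotone foliations.

\emph{Step 3: the general case.} Let $d^\pm$ be the signed distance from the plane spanned by $\partial D^\pm$, with $d^-$ negative on the side of $D^-$ and $d^+$ positive on the side of $D^+$. The ideal boundary of $\{\tau\ge\tau_+\}$ misses $D^-$, so $d^-$ attains a minimum $s$ on this set. The comparison principle gives $\tanh s\ge H(\tau_+)\ge H_2$. Arguing in the same way with the maximum of $d^+$ on $\{\tau\le\tau_-\}$, we obtain
$$\tau<\tau_+\ \text{ on }\{d^-<\artanh H_2\}~,\qquad\tau>\tau_-\ \text{ on }\{d^+>\artanh H_1\}~.$$
Along the common perpendicular of the two planes, $d^--d^+$ is a constant smaller than $\delta$. The two sets therefore intersect, which contradicts $\tau_+\le\tau_-$.
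\end{proof}

\subsection{Construction of the manifolds}
Fix a smooth function $\chi:\R\to[0,1]$ of period $\log5$ such that $\chi(\log x_1)$ equals $1$ on $[0.9,1.1]$ and $0$ on $[2,4]$. For $0<\delta<\eta<1/10$, put
$$\theta=2\eta\chi+\delta/5~,\qquad w(x_1)=x_1\,\theta(\log x_1)~,\qquad\Omega=\{x_1>0,\ |x_2|<w(x_1)\}~.$$
Then $\Omega$ is a Jordan domain invariant under $z\mapsto5z$. Its boundary $\Lambda$ is smooth away from $0$ and $\infty$. The domain $\Omega$ contains the set in condition $(a)$, and $\overline\Omega$ misses the discs in condition $(b)$.

\begin{prop}\label{prop:closed}
For all sufficiently small $\eta$ and all $\delta\in(0,\eta)$, there are nearly-Fuchsian manifolds $M_n$, with limit sets $\Lambda_n$ and complementary components $\Omega_n^\pm$, such that:
\begin{enumerate}
\item[$i)$] every compact subset of $\Omega$ lies in $\Omega_n^-$ for large $n$, and every compact subset of $\CP^1\setminus\overline\Omega$ lies in $\Omega_n^+$ for large $n$;
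\item[$ii)$] if $g_n$ are M\"obius transformations and the sets $\Hull(g_n\Lambda_n)$ have a common point, then a subsequence of $g_n\Lambda_n$ converges in the Hausdorff topology to a round circle or to a M\"obius image of $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a conformal metric on $\Omega$.} Let
$$\rho=x_1-m(x_1)\,x_2^2~,\qquad m=x_1/w^2~.$$
On $\overline\Omega\setminus\{0,\infty\}$ the function $\rho$ has no critical points, satisfies $0\le\rho\le x_1$, and vanishes exactly on the boundary. Also $\rho(5z)=5\rho(z)$. For small $\eta$ we have $x_1(1/m)''=(\theta^2)'+(\theta^2)''\le1$. For a unit vector $X=(X_1,X_2)$,
$$\nabla^2\rho(X,X)=-m''x_2^2X_1^2-4m'x_2X_1X_2-2mX_2^2\le(1/m)''\,m^2x_2^2X_1^2~.$$
It follows that $2\rho\,\nabla^2\rho(X,X)\le2m^2x_2^2\le|\nabla\rho|^2/2$. So the endomorphism $B^*$ in \eqref{eq:Bstarflat} is positive definite up to the boundary. It is invariant under $z\mapsto5z$, and hence its eigenvalues lie in a compact subset of $(0,\infty)$.

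\emph{Step 2: localization.} Let $f:\Hyp^2\to\Omega$ be a Riemann map, with Schwarzian derivative $\phi$. It conjugates $z\mapsto5z$ to a hyperbolic isometry $\gamma_0$. Denote by $\mathsf a$ the axis of $\gamma_0$ and by $d$ the distance to $\mathsf a$. Define $v$ by $e^{2v}g=f^*(|\dd z|^2/\rho^2)$. Both $v$ and $\phi$ are $\gamma_0$-invariant.

By the Kellogg--Warschawski theorem, $f$ extends smoothly and with nonzero derivative to $\partial\Hyp^2$ minus the endpoints of $\mathsf a$. Since $\rho$ is a defining function, $v$ also extends smoothly there. Consequently, in the hyperbolic metric,
$$v=O(1)~,\qquad|\dd v|+|\nabla^2v|=O(e^{-d})~,\qquad|\phi|=O(e^{-2d})~.$$
Replace $v$ by $\chi_0(d/R)\,v$, where $\chi_0$ is a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $\{d\ge R\}$, the right-hand side of \eqref{eq:Bstar} becomes $g+O(1/R)$. Fixing $R$ large, we may thus assume that $v$ is supported within bounded distance of $\mathsf a$, while the eigenvalues of $B^*$ remain in a compact subset of $(0,\infty)$. By \eqref{eq:epstein}, Proposition \ref{prop:small} applies to the Epstein surface of $(f,e^{2v}g)$. One of its Gauss maps is $f$, so its ideal boundary is $\Lambda$.

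\emph{Step 3: Poincar\'e series.} Choose a closed hyperbolic surface $\Hyp^2/\Gamma_1$ on which $\gamma_0$ represents a simple closed geodesic. Finitely generated subgroups of surface groups are separable \cite{Sco}. Hence there is a decreasing sequence of finite index subgroups $\Gamma_n$ of $\Gamma_1$ with intersection $\langle\gamma_0\rangle$. Only finitely many double cosets of $\langle\gamma_0\rangle$ in $\Gamma_1$ move $\mathsf a$ to within a given distance of itself. So the least distance $R_n$ between distinct $\Gamma_n$-translates of $\mathsf a$ tends to infinity. Define
$$v_n=\sum_{\gamma\in\langle\gamma_0\rangle\backslash\Gamma_n}v\circ\gamma~,\qquad\phi_n=\sum_{\gamma\in\langle\gamma_0\rangle\backslash\Gamma_n}\gamma^*\phi~.$$

The $\Gamma_1$-translates of $\mathsf a$ are uniformly separated, so $O(e^k)$ of them meet any ball of radius $k$. At each point of $\Hyp^2$, all $\Gamma_n$-translates other than a nearest one are at distance at least $R_n/2$. Their total contribution to $\phi_n$ is therefore $O(e^{-R_n/2})$, and their contribution to $v_n$ vanishes for large $n$. Thus $\phi_n$ is a holomorphic quadratic differential. For large $n$, the functions $v_n$ are uniformly bounded, and the endomorphisms $B_n^*$ given by \eqref{eq:Bstar} have eigenvalues in a fixed compact subset of $(0,\infty)$. Furthermore $(v_n,\phi_n)\to(v,\phi)$ in $C^\infty_{\rm loc}$.

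Choose maps $f_n$ with Schwarzian derivative $\phi_n$, normalized so that $f_n\to f$. The Epstein maps $\iota_n$ of $(f_n,e^{2v_n}g)$ are equivariant under representations of $\Gamma_n$. By \eqref{eq:epstein} and Proposition \ref{prop:small}, for large $n$ these representations define nearly-Fuchsian manifolds $M_n$, and the $\iota_n$ are quasi-isometric embeddings of $\Hyp^2$ with uniform constants. We label the components so that $\Omega_n^-=f_n(\Hyp^2)$.

\emph{Step 4: limits.} The two Gauss maps of $\iota_n$ converge in $C^\infty_{\rm loc}$ to diffeomorphisms onto $\Omega$ and $\CP^1\setminus\overline\Omega$. This proves $i)$.

For $ii)$, the Morse lemma shows that $\Hull(\Lambda_n)$ lies within a uniform distance of the image of $\iota_n$. So there are points $p_n\in\Hyp^2$ such that $g_n\iota_n(p_n)$ is bounded. After passing to a subsequence, there are two cases.

If the distance from $p_n$ to $\Gamma_n\mathsf a$ is bounded, we use $\Gamma_n$ to move $p_n$ into a fixed compact set. This changes $g_n$ but not $g_n\Lambda_n$. A subsequence of $g_n\iota_n$ then converges to an isometric image of the surface of Step 2.

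If that distance tends to infinity, the pairs $(v_n,\phi_n)$ recentred at $p_n$ converge to $(0,0)$. A subsequence of the recentred maps $g_n\iota_n$ then converges to a totally geodesic embedding.

In either case, the ideal boundaries converge as well, because the embeddings are uniformly quasi-isometric.
\end{proof}

\subsection{The minimal surface}
By Schoen's estimate \cite{Sch}, there is a universal bound $A_0$ for the principal curvatures of closed two-sided stable minimal surfaces in complete hyperbolic three-manifolds. Call a complete connected immersed minimal surface in $\Hyp^3$ \emph{admissible} if its principal curvatures are bounded by $A_0$. A sequence of pointed admissible surfaces with bounded base points has a subsequence converging smoothly to an admissible surface. For a closed set $K\subset\Hyp^3$, the union $\mathcal U(K)$ of all admissible surfaces contained in $K$ is therefore closed. It is also invariant under the isometries that preserve $K$.

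\begin{lemma}\label{lem:minimal}
Let $\epsilon>0$. For all sufficiently small $\eta$ and all $\delta\in(0,\eta)$, every admissible surface contained in $\Hull(\Lambda)$ has principal curvatures in $(-1-\epsilon,1+\epsilon)$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for parameters $\delta_j<\eta_j\to0$. Let $w_j$ be the corresponding functions, extended by zero to $x_1\le0$, and let $K_j$ be the corresponding convex hulls. The functions $w_j$ are $O(\eta_j)$-Lipschitz, and the ideal boundary of $K_j$ lies in $\{|x_2|=w_j(x_1)\}\cup\{\infty\}$. Also $K_j$ lies in the wedge $\{|x_2|\le x_1\}$. By \emph{rescaling at} a point we mean applying the $x_1$-translation and the dilation that bring it to $x_1=0$, $x_3=1$.

\emph{Step 1: a height bound.} We claim that there is a constant $C$ such that, for large $j$,
\begin{equation}\label{eq:low}
x_3\le C\,w_j(x_1)\qquad\text{on }\mathcal U(K_j)~.
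\end{equation}
Let $\varrho=\sqrt{x_1^2+x_3^2}$ and $q_j=x_3/w_j(\varrho)$. Since $|w_j(\varrho)-w_j(x_1)|=O(\eta_j)\,x_3$ on $K_j$, it suffices to bound $q_j$ uniformly on $\mathcal U(K_j)$. The function $q_j$ is invariant under dilation by $5$, and $q_j\le5x_3/(\delta_j\varrho)$. So it attains its maximum on $\mathcal U(K_j)$, at a point $X_j$ of an admissible surface $S_j\subset K_j$.

A smooth surface contained in the wedge cannot meet its edge, so $x_1>0$ at $X_j$. Differentiating along the circle on which $\varrho$ and $x_2$ are constant then shows that $\dd q_j\ne0$ at $X_j$. As $q_j$ does not depend on $x_2$, the vector $\partial/\partial x_2$ is tangent to $S_j$ at $X_j$.

Suppose that $q_j(X_j)\to\infty$ along a subsequence. After rescaling at $X_j$, the ideal boundaries of the $K_j$ accumulate only on $\R\cup\{\infty\}$. The rescaled surfaces $S_j$ then subconverge smoothly to the plane $\{x_2=0\}$, to which $\partial/\partial x_2$ is not tangent. This contradiction proves \eqref{eq:low}.

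\emph{Step 2: blow-up.} Now let $X_j$ be a point of an admissible surface $S_j\subset K_j$ at which a principal curvature is at least $1+\epsilon$. Along a subsequence, the value of $w_j(x_1)/x_3$ at $X_j$ tends to some $b\in[1/C,\infty]$. We rescale at $X_j$.

If $b=\infty$, we also translate in $x_2$ so that $X_j=(0,0,1)$. The ideal boundaries then accumulate on at most one line together with $\infty$. The limit of the surfaces $S_j$ is therefore totally geodesic, which is absurd.

So $b<\infty$, and the ideal boundaries accumulate only on $\Lambda_b=\{x_2=\pm b\}\cup\{\infty\}$. The rescaled points $X_j$ stay bounded, since they lie in the rescaled hulls. By \eqref{eq:low}, we obtain in the limit an admissible surface contained in
$$K=\Hull(\Lambda_b)\cap\{x_3\le Cb\}~,$$
with a principal curvature at least $1+\epsilon$ at some point.

\emph{Step 3: identification of the limit.} The parabolic catenoid (see \cite{dCD})
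$$|x_2|=\int_{x_3}^1\frac{s^2\,\dd s}{\sqrt{1-s^4}}~,\qquad0<x_3\le1~,$$
is a minimal surface with principal curvatures $\pm x_3^2\in[-1,1]$. Its profile is a convex arch, so its dilates foliate $\Hyp^3$. Define a function $\beta$ on $\Hyp^3$ by requiring that the leaf through $X$ have ideal boundary $\Lambda_{\beta(X)}$.

Both $\beta$ and $\mathcal U(K)$ are invariant under $x_1$-translations. The quotient of $K$ by these translations becomes compact after adding the two ideal points $(x_2,x_3)=(\pm b,0)$, and $\beta$ tends to $b$ at these points. If $\beta$ were not identically $b$ on $\mathcal U(K)$, it would attain there a maximum or a minimum different from $b$. By the strong maximum principle, the corresponding leaf would lie in $K$. This is impossible, since its ideal boundary is not contained in $\Lambda_b$. So the surface found in Step 2 is a parabolic catenoid, and its principal curvatures are at most $1$. This is a contradiction.
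\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Given $\epsilon>0$, choose $\eta$ small enough for Proposition \ref{prop:closed} and Lemma \ref{lem:minimal}, and take $\delta$ from Proposition \ref{prop:obstruction}. Let $\Omega$ be the resulting domain, and let $M_n$ be the nearly-Fuchsian manifolds of Proposition \ref{prop:closed}.

At a smooth point of $\Lambda$ there are two tangent round discs, one on each side of $\Lambda$. Shrinking them slightly, we get closed discs in $\Omega$ and in $\CP^1\setminus\overline\Omega$ at distance less than $\delta$. By item $i)$ of Proposition \ref{prop:closed}, $M_n$ satisfies conditions $(a)$, $(b)$ and $(c)$ for large $n$. Hence it has no CMC foliation.

By \cite{SY,SU,FHS,Uhl}, $M_n$ contains a closed embedded minimal surface of least area in the homotopy class of the fibre. It lies in the convex core and is stable, so its lift is an admissible surface in $\Hull(\Lambda_n)$. Suppose that for infinitely many $n$ it had a principal curvature at least $1+\epsilon$ at some point. Move these points to a fixed point of $\Hyp^3$ and apply item $ii)$ of Proposition \ref{prop:closed}. In the limit we obtain an admissible surface with a principal curvature at least $1+\epsilon$, contained either in a plane or in an isometric image of $\Hull(\Lambda)$. The first case is absurd, and the second contradicts Lemma \ref{lem:minimal}. Therefore $M=M_n$ has the three required properties for all large $n$.
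\end{proof}

\end{document}
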